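\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand\R{\mathbb R}
\newcommand\dd{\mathrm d}
\newcommand\cM{\mathcal M}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\newcommand\step[1]{\medskip\noindent\textbf{Step #1.}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Stable formation of needles in the aggregation equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the aggregation equation in $\R^d$, $d\ge2$, with the kernel $|x|^\alpha/\alpha$, $1\le\alpha<2$. Bertozzi, Garnett and Laurent conjectured that general solutions behave locally like radially decreasing ones when they blow up. We show that this fails for an open set of smooth initial conditions, on which no symmetry is imposed. The mass concentrates along a curve which remains $C^1$ up to the blow-up time, and no blow-up limit is radially symmetric. For $\alpha>1$ we obtain a sharp relation between the density and the distance to this curve. For the kernel $|x|$ we prove that the maximal density grows faster than any power, in contrast with the self-similar growth observed for radial solutions. The proofs follow the solution along the characteristics and compare its growth with the speed at which they approach the curve.
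\end{abstract}

\section{Introduction}

The subject of this article is the aggregation equation
\begin{equation}\label{eq:main}
\begin{cases}
\partial_tu-\nabla\cdot\big(u\,\nabla K*u\big)=0,& t>0,\ x\in\R^d,\\
u(0,x)=u_0(x),
\end{cases}
\qquad K(x)=\frac{|x|^\alpha}{\alpha},
\end{equation}
where $d\ge2$ and $1\le\alpha<2$. Here $u$ is the density of a population whose members attract each other at a distance, as in models of swarming \cite{ME}. The most studied case is $K(x)=|x|$, in which the attraction does not depend on the distance.

Smooth solutions of \eqref{eq:main} blow up in finite time \cite{BL,BCL}. We refer to Bertozzi, Laurent and Rosado \cite{BLR} and to Dong \cite{Dong} for the $L^q$ theory, and to Carrillo et al.\ \cite{CDFLS} for the continuation of solutions as measures. The shape of the singularity has been investigated mainly under radial symmetry. Huang and Bertozzi \cite{HB,HB2} observed numerically a self-similar blow-up of the second kind, with a radially decreasing profile and an algebraic growth of the density. The exponents were further computed by Huang, Witelski and Bertozzi \cite{HWB}. Bertozzi, Garnett and Laurent \cite{BGL} proved that radially decreasing solutions keep this structure, even after a Dirac mass has appeared at the origin. They conjectured \cite[Section 1]{BGL} that this class also describes the local behavior of general, non-radial solutions at the blow-up time.

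Our goal is to disprove this conjecture for every $d\ge2$ and every $\alpha\in[1,2)$. We show that a sufficiently elongated population becomes ever more elongated, and blows up as a needle.

A related idea appears in the work of Fu, Griette and Magal \cite{FGM} on a hyperbolic Keller--Segel equation, in which the interaction is repulsive. They single out one characteristic, the separatrix. They then compare, along the other characteristics, the growth rate of the density with the rate of change of the distance to the separatrix, and deduce that a jump is formed. In our setting, a material curve plays a similar role. If all the mass lay on the $x_1$-axis, a characteristic $x=(x_1,x')$ would satisfy
\[
\dot x'=-g\,x',\qquad \dot u=(d+\alpha-2)\,g\,u,\qquad g=|x|^{\alpha-2}*u.
\]
The product $u|x'|^{d+\alpha-2}$ would therefore be constant, whereas a round concentration makes it unbounded. For $\alpha>1$ we prove that the thickness and the bending of the population produce only time-integrable errors in this balance. For $\alpha=1$ the balance is critical, and we compare instead the rate of thinning with the growth of the mass per unit length.

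The closest results that we know of concern the Newtonian kernel $\alpha=2-d$. Bertozzi, Laurent and L\'eger \cite{BLL} showed that elliptical patches collapse onto sets of lower dimension, and Hmidi and Li \cite{HL} proved that certain flat symmetric patches in the plane collapse onto segments. In that case the density solves a closed ordinary differential equation along the characteristics, and a whole patch blows up at once. We are not aware of an earlier description of a stable non-radial singularity for the kernels considered here. Two of our tools are borrowed from fluid mechanics: the propagation of a modulus of continuity, as in Kiselev, Nazarov and Volberg \cite{KNV}, and estimates along a transported vector field, as in Chemin \cite{Chemin} and Bertozzi and Constantin \cite{BC}.

Section 2 contains the statements. In Section 3 we prove bounds which hold for all solutions, and we show that material curves straighten at small scales. In Section 4 we prove the formation of a needle, first for $\alpha>1$ and then for $\alpha=1$, and we identify the blow-up limits.

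\section{Main results and comments}

We write $x=(x_1,x')\in\R\times\R^{d-1}$, $\hat z=z/|z|$, and
\[
p=2-\alpha\in(0,1],\qquad \kappa=d-p,\qquad v=-\nabla K*u,\qquad A=\nabla^2K*u,\qquad g=|x|^{-p}*u.
\]
Since $\nabla^2K(z)=|z|^{-p}(I-p\,\hat z\otimes\hat z)$, we have
\begin{equation}\label{eq:A}
(1-p)\,g\,I\le A\le g\,I,\qquad \operatorname{tr}A=\kappa g.
\end{equation}
Initial conditions are always non-negative, non-zero, $C^1$ and compactly supported. As $\nabla^2K$ is locally integrable, the usual iteration along the characteristics gives a unique maximal solution $u\in C^1([0,T)\times\R^d)$, with compact support in $x$ (compare \cite{BL,BCL,BLR}). The flow $X(t,\cdot)$ of $v$ is a $C^2$ diffeomorphism, and $\|u(t)\|_\infty$ is unbounded if $T<\infty$. A dot denotes the derivative along the characteristics, so that $\dot u=\kappa gu$.

We measure the concentration of the solution by
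\[
\cM(t):=\sup_{x\in\R^d,\ r>0}\ r^{-p}\int_{B_r(x)}u(t,y)\,\dd y,
\]
which has the same scaling as $g$.

\begin{prop}[Blow-up rate]\label{prop:rate}
For every initial condition, $T$ is finite, $\cM$ is non-decreasing, $\cM(t)\to\infty$ as $t\to T$, and $\cM(t)\le 2^p/(p(T-t))$. If $\alpha>1$, there is $C=C(d,\alpha)$ such that
\begin{equation}\label{eq:typeI}
\|g(t)\|_\infty\le\frac{C}{T-t},\qquad \|u(t)\|_\infty\le\|u_0\|_\infty\Big(\frac T{T-t}\Big)^{C}.
\end{equation}
\end{prop}

\begin{defn}[Blow-up limits]
A \emph{blow-up limit} at $x_*$ is a non-zero weak-$*$ limit of measures
\[
\mathfrak m_k=\frac{r_k^{\kappa}}{\cM(t_k)}\,u(t_k,x_k+r_ky)\,\dd y,\qquad t_k\to T,\quad x_k\to x_*,\quad r_k>0.
\]
\end{defn}

These measures give mass at most $R^p$ to every ball of radius $R$. By choosing almost optimal balls in the definition of $\cM(t_k)$, we see that every solution has blow-up limits. For a radially decreasing solution these balls can be centered at the origin, and the limits are then radial. The conjecture of \cite{BGL} is worded informally. We take it to assert, at the very least, that \emph{some} blow-up limit is radially symmetric about some point.

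\begin{assumption}[Thin initial condition]\label{as:thin}
We have $u_0(x)=\varepsilon^{1-d}\psi(x_1,x'/\varepsilon)$, where $\psi\ge0$ is supported in $[0,\frac12]\times\overline B_1$, $\int\psi>1$, $\|\psi\|_{C^1}<C_0$, and $\varepsilon>0$ is smaller than a constant depending only on $d$, $\alpha$ and $C_0$.
\end{assumption}

This condition is open in the $C^1$ topology, among initial conditions supported in $[0,\frac12]\times\overline B_\varepsilon$. When $\alpha>1$ much less is needed.

\begin{assumption}[Concentration along a line]\label{as:line}
We have $\alpha>1$, the support of $u_0$ has diameter at most $R$, and $\Delta_0:=\sup_xu_0(x)|x'|^\kappa$ satisfies
\[
\Delta_0\ln\Big(2+\frac{R^\kappa\|u_0\|_\infty}{\Delta_0}\Big)<\delta\,\|g(0)\|_\infty,
\]
where $\delta>0$ is a small constant depending only on $d$ and $\alpha$.
\end{assumption}

This condition is open in the uniform topology, among initial conditions supported in a fixed ball of diameter $R$. For $\alpha>1$ it follows from Assumption \ref{as:thin}, since its left-hand side is then $O(\varepsilon^{1-p}|\ln\varepsilon|)$ while $\|g(0)\|_\infty\ge1$.

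We call \emph{axis} the image $\Gamma_t$ of the line $\{x'=0\}$ by $X(t,\cdot)$.

\begin{thm}[Formation of a needle]\label{thm:main}
Let Assumption \ref{as:thin} or Assumption \ref{as:line} hold. Then $\Gamma_t$ is a graph $x'=f(t,x_1)$ for all $t<T$, and $f(t,\cdot)$ converges in $C^1_{\rm loc}$ to a function $f(T,\cdot)$ as $t\to T$. Let $\mathfrak m$ be a blow-up limit at $x_*$, and let $e=(1,\partial_{x_1}f(T,x_{*,1}))$.
\begin{enumerate}
\item[\rm(i)] If $\alpha>1$, then $\mathfrak m$ is supported in a line parallel to $e$.
\item[\rm(ii)] If $\alpha=1$, the same holds when $r_k\ge(T-t_k)^j$ for some fixed $j$. In any case, $\mathfrak m$ is either supported in such a line or invariant under the translations along $e$.
\end{enumerate}
In particular, no blow-up limit is radially symmetric.
\end{thm}

The next two results say how thin the needle is.

\begin{thm}[Density near the axis]\label{thm:sub}
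Let Assumption \ref{as:line} hold. There is $C>0$ such that, for all $t<T$, $a\in\R^d$ and $x=X(t,a)$,
\[
C^{-1}u_0(a)|a'|^\kappa\le u(t,x)\,|x'-f(t,x_1)|^\kappa\le C\,u_0(a)|a'|^\kappa.
\]
\end{thm}

\begin{thm}[The kernel $|x|$]\label{thm:crit}
Let $\alpha=1$, let Assumption \ref{as:thin} hold, and set $\mu(t,s)=\int u(t,s,x')\,\dd x'$. There is $c>0$ such that the section of the support of $u(t)$ by $\{x_1=s\}$ has diameter at most $2\exp(-\mu(t,s)^c)$. Moreover, for $t$ close to $T$,
\[
\|u(t)\|_\infty\ge\exp\big((T-t)^{-c}\big).
\]
\end{thm}

Thus, for the kernel $|x|$, no self-similar law with algebraic exponents can describe the growth of the density of these solutions.

\begin{rem}
We do not treat $\alpha<1$. We do not claim that small smooth perturbations of a radial solution form needles. Blow-up limits describe the approach to the singularity, and we do not decide whether the limit of $u(t)$ at time $T$ can have an atom.
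\end{rem}

\section{Properties of the time-dependent solutions}

\subsection{Bounds valid for all solutions}

By \eqref{eq:A} we have $A\ge0$, so the distance between two characteristics never increases. The center of mass is conserved, so the support stays bounded. We shall also use the elementary inequality
\begin{equation}\label{eq:gradK}
|\nabla K(y)-\nabla K(z)|\le C|y-z|(|y|+|z|)^{-p}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
The proof has three steps. The first is a local form of the contraction argument of \cite{BCL,CDFLS}.

\step1 We bound $\cM$. Let a compact set of mass $m>0$ be transported by the flow. Let $\ell(t)$ be its diameter, attained at $x$ and $y$. The quantity
\[
(x-y)\cdot\big(\nabla K(x-w)-\nabla K(y-w)\big)=\frac{(x-y)\cdot(x-w)}{|x-w|^p}+\frac{(y-x)\cdot(y-w)}{|y-w|^p}
\]
is non-negative for all $w$, by convexity of $K$. If $w$ belongs to the set, both numerators are non-negative and their sum is $\ell^2$, so it is at least $\ell^{2-p}$. Hence $\frac{\dd}{\dd t}\ell^p\le-pm$ almost everywhere. Since $\ell>0$ before $T$, we get $T<\infty$ and
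\begin{equation}\label{eq:diam}
p\,m\,(T-t)\le\ell(t)^p.
\end{equation}
This gives the upper bound on $\cM$. The monotonicity of $\cM$ holds because distances do not increase.

\step2 We show that $\cM$ is unbounded. We split the integral defining $g$ at the distances $(2+\|u\|_\infty)^{-1/\kappa}$ and $1$. This gives $g\le C(1+\cM)\ln(2+\|u\|_\infty)$. If $\cM$ were bounded, the equation $\dot u=\kappa gu$ would keep $u$ bounded up to $T$, which is impossible.

\step3 We prove \eqref{eq:typeI}. Let $p<1$. By \eqref{eq:A}, two characteristics $x$ and $y$ satisfy
\[
-\frac{\dd}{\dd t}\ln|x-y|\ge(1-p)\int_0^1g(x+\tau(y-x))\,\dd\tau\ge(1-p)\int\frac{u(w)\,\dd w}{(|x-w|+|x-y|)^p}.
\]
We differentiate $g(t,X(t,a))=\int|X(t,a)-X(t,b)|^{-p}u_0(b)\,\dd b$ and obtain
\[
\dot g(x)\ge\frac{p(1-p)}{2^p}\iint_{|x-y|\le|x-w|}\frac{u(y)u(w)}{|x-y|^p|x-w|^p}\,\dd y\,\dd w=\frac{p(1-p)}{2^{1+p}}\,g(x)^2.
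\]
Since $g$ is finite before $T$, this gives the first bound in \eqref{eq:typeI}. The second follows from $\dot u=\kappa gu$.
\end{proof}

\subsection{Material curves}

From now on we assume $T\le1$, and we set
\[
\lambda=\lambda(t):=\frac1{T-t}\ge1 .
\]
Let $\theta_0\le1/40$ be a small constant, depending only on $d$ and $p$, to be fixed in Proposition \ref{prop:straight}. We call \emph{material graph} the image by the flow of a line parallel to the $x_1$-axis, as long as it is a graph $x'=f(t,s)$, $s=x_1$, whose slope $\theta=\partial_sf$ satisfies $|\theta|\le\theta_0$. At a point of the graph we define $Y$, $\phi$ and the linear map $\Pi$ by
\[
Y=(1,\theta),\qquad \partial_{a_1}X=e^{-\phi}Y,\qquad \Pi z=z'-z_1\theta.
\]
We have $\Pi Y=0$, and $\phi\ge0$ because $|\partial_{a_1}X|\le1$. The derivative of $\partial_{a_1}X$ is $-A\,\partial_{a_1}X$, hence
\begin{equation}\label{eq:slope}
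\dot\phi=(AY)_1,\qquad \dot\theta=-\Pi AY.
\end{equation}
Let $\xi(x)=x'-f(t,x_1)$, and let $y=(x_1,f(t,x_1))$. Since $\partial_tf=\Pi v(y)$, we have along any characteristic $x$
\begin{equation}\label{eq:xi}
\dot\xi=\Pi\big(v(x)-v(y)\big),\qquad\text{with $\Pi$ taken at $y$.}
\end{equation}

Recall that $\mu(t,n)=\int u(t,n,x')\,\dd x'$. We denote by $q(s,n)$ the slope of the chord between the abscissas $s$ and $n$, which is the mean of $\theta$ between them. We always write $h=n-s$, and we set
\[
B(s,n)=\frac p{|h|^p}\,\frac{1+q(s,n)\cdot\theta(s)}{(1+|q(s,n)|^2)^{1+p/2}}\in\Big[\frac p{2|h|^p},\frac{2p}{|h|^p}\Big],
\]
\[
\cL\theta(s)=\int B(s,n)\big(q(s,n)-\theta(s)\big)\mu(n)\,\dd n,\qquad
E(s)=\int\frac{|q(s,n)-\theta(s)|}{|h|^p}\,\mu(n)\,\dd n.
\]
The quantity $E$ measures the bending of the graph. The next lemma shows that $\cL\theta$ would be the value of $\dot\theta$ if all the mass were on the graph.

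\begin{lem}[Projection on the graph]\label{lem:proj}
Let $y=(s,f(t,s))$ and $w=(n,w')$ with $n\neq s$. With $\Pi$ and $Y$ taken at $y$,
\begin{align}
\big|\Pi\nabla^2K(w-y)Y+B(s,n)\big(q(s,n)-\theta(s)\big)\big|&\le\frac C{|h|^p}\min\Big(1,\frac{|\xi(w)|}{|h|}\Big),\label{eq:proj1}\\
\frac{|\Pi(w-y)|}{|w-y|}&\le|q(s,n)-\theta(s)|+2\min\Big(1,\frac{|\xi(w)|}{|h|}\Big).\label{eq:proj2}
\end{align}
\end{lem}

\begin{proof}
We have $-\Pi\nabla^2K(z)Y=p|z|^{-p}(\hat z\cdot Y)\Pi\hat z$. This equals $B(q-\theta)$ when $z=h(1,q)$, that is, when $w$ is on the graph. On the hyperplane $z_1=h$, this function of $z$ is bounded by $C|h|^{-p}$ and its gradient by $C|h|^{-p-1}$. This proves \eqref{eq:proj1}. For \eqref{eq:proj2}, we use $\Pi(w-y)=h(q-\theta)+\xi(w)$ and $|\Pi z|\le2|z|$.
\end{proof}

\begin{prop}[Straightening]\label{prop:straight}
Consider a material graph on a time interval $[0,t_*]$, $t_*<T$. Suppose that, for some $\eta\in(0,1]$,
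\begin{equation}\label{eq:H1}
|\dot\theta-\cL\theta|\le\eta\lambda^{3/4}.
\end{equation}
\begin{enumerate}
\item[\rm(i)] We have $|\theta|\le4\eta$.
\item[\rm(ii)] Suppose moreover that, for some $C_1\ge1$, all intervals $J$ and all $s,\tilde s$,
\begin{equation}\label{eq:H2}
\int_\R\mu\le C_1,\qquad\int_J\mu\le C_1\lambda|J|^p,\qquad|\theta(s)-\theta(\tilde s)|\le C_1\lambda^{C_1}|s-\tilde s|^{1/4}.
\end{equation}
Then there are $C>0$ and $\sigma\in(0,\frac14]$, depending only on $d$, $p$ and $C_1$, such that
\begin{equation}\label{eq:osc}
|\theta(s)-\theta(\tilde s)|\le C\lambda^{-\sigma}\ \text{ for }|s-\tilde s|\le\lambda^{-1/2},\qquad E\le C\eta^{1/2}\lambda^{1-\sigma}.
\end{equation}
\item[\rm(iii)] If \eqref{eq:H1} and \eqref{eq:H2} hold on $[0,T)$, then $f(t,\cdot)$ converges in $C^1_{\rm loc}$ as $t\to T$.
\end{enumerate}
\end{prop}

\begin{proof}
We proceed in four steps.

\step1 We prove (i). Since $A$ vanishes at infinity, $\theta\to0$ as $|s|\to\infty$, uniformly on $[0,t_*]$. At a maximum point of $|\theta|$ we have $\theta\cdot\cL\theta\le0$. As $\theta=0$ at $t=0$, we get $|\theta|\le\eta\int_0^T\lambda^{3/4}\le4\eta$.

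\step2 We propagate a modulus of continuity. Let $\nu\in(0,\frac14]$ be small, depending on $d$, $p$ and $C_1$. Suppose that $|\theta(s)-\theta(\tilde s)|\le N_1|s-\tilde s|^\nu$ at a time $t_1$, with $N_1>0$. We claim that, for all $\delta'>0$ and $t\ge t_1$,
\begin{equation}\label{eq:modulus}
|\theta(s)-\theta(\tilde s)|<N(t)|s-\tilde s|^\nu+\beta(t),\qquad N=N_1\lambda^{\nu/4},\quad\beta=2\int_{t_1}^t\lambda^{3/4}+\delta'(1+t).
\end{equation}
If not, since $\theta$ is uniformly continuous and vanishes at infinity, there is a first time at which equality holds for some pair of points. We may take their abscissas to be $0$ and $r>0$. Write $\theta(0)-\theta(r)=\Psi\mathsf e$, with $|\mathsf e|=1$ and $\Psi=Nr^\nu+\beta$. We estimate $\mathsf e\cdot(\cL\theta(0)-\cL\theta(r))$ by splitting the integral at $|n|=R_0r$, where $R_0\ge4$. Let
\[
G=\int_{|n|>R_0r}\frac{\mu(n)}{|n|^p}\,\dd n,\qquad m=\int_{|n|\le R_0r}\mu(n)\,\dd n.
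\]

\emph{Distant mass.} Let $|n|>R_0r$, and write $B_s=B(s,n)$ and $q_s=q(s,n)$. The integrand is $\mu(n)$ times the scalar product of $\mathsf e$ with
\[
-B_0\big(\theta(0)-\theta(r)\big)+B_0(q_0-q_r)+(B_0-B_r)\big(q_r-\theta(r)\big).
\]
On the convex hull of $\{0,r,n\}$, the oscillation of $\theta$ is at most $2\min(\theta_0,(|n|/r)^{1/4}\Psi)$. This bounds $|q_r-\theta(r)|$. Since $q_0-q_r=\frac rn(q(0,r)-q_r)$, it also gives $|q_0-q_r|\le2(r/|n|)^{3/4}\Psi$, and then $|B_0-B_r|\le C|n|^{-p}(r/|n|+\Psi)$. The last two terms are therefore bounded by $C(R_0^{-3/4}+\theta_0)|n|^{-p}\Psi$. We fix $R_0$ large and $\theta_0$ small, in terms of $d$ and $p$ only. The distant mass then contributes at most $-\frac p4G\Psi$.

\emph{Nearby mass.} For $s\in\{0,r\}$, let $k_s(a)$ be the integral of $B(s,n)|n-s|^{-1}\mu(n)$ over those $n\in[-R_0r,R_0r]$ for which $a$ lies between $s$ and $n$. Since $q$ is a mean of $\theta$, the nearby mass contributes
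\[
\int(k_0\psi_0+k_r\psi_r)\,\dd a,\qquad\psi_0(a)=\mathsf e\cdot(\theta(a)-\theta(0)),\quad\psi_r(a)=\mathsf e\cdot(\theta(r)-\theta(a)).
\]
We have $\psi_0+\psi_r=-\Psi$. Moreover
\[
\psi_0(a)=\mathsf e\cdot(\theta(a)-\theta(r))-\Psi\le N(|a-r|^\nu-r^\nu)\le\nu Nr^{\nu-1}|a|,
\]
and likewise $\psi_r(a)\le\nu Nr^{\nu-1}|a-r|$. Also $\int k_s(a)|a-s|\,\dd a\le Cr^{1-p}m$. We separate the common part of the two kernels, and find that the contribution is at most
\[
-\Psi O+C\nu Nr^\nu\,\frac m{r^p},\qquad O:=\int\min(k_0,k_r)\,\dd a.
\]
Let $F(a)=\int_{-R_0r}^a\mu$. By considering the cases $a<0$, $0<a<r$ and $a>r$, we see that $\min(k_0,k_r)\ge c\,r^{-p-1}\min(F,m-F)$ on $[-R_0r,R_0r]$. If $n_0$ is a median of $\mu$ on this interval, then \eqref{eq:H2} gives, for every $\zeta>0$,
\begin{equation}\label{eq:overlap}
O\ge\frac c{r^{p+1}}\int_{|n|\le R_0r}|n-n_0|\,\mu(n)\,\dd n\ge c\,\zeta\Big(\frac m{r^p}-C_1(2\zeta)^p\lambda\Big).
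\end{equation}

\emph{Conclusion.} We follow the two points along their characteristics. By \eqref{eq:gradK} we have $\dot r\ge-Cr(G+mr^{-p})$. Since $\Psi\ge Nr^\nu$ and $\dot N=\frac\nu4\lambda N$, we obtain at the time of contact
\[
0\le\frac{\dd}{\dd t}\big(\Psi-Nr^\nu-\beta\big)\le Nr^\nu\Big[\Big(C_2\nu-\frac p4\Big)G+C_2\nu\frac m{r^p}-O-\frac\nu4\lambda\Big]-\delta',
\]
where $C_2=C_2(d,p)$. Choose $\zeta$ such that $2C_1C_2(2\zeta)^p\le\frac14$. Then choose $\nu$ such that $C_2\nu\le\min(p/4,c\zeta/2)$. If $mr^{-p}\le2C_1(2\zeta)^p\lambda$, the second term in the bracket is absorbed by $\nu\lambda/4$. Otherwise it is absorbed by $O$, thanks to \eqref{eq:overlap}. In both cases the bracket is non-positive. This contradiction proves \eqref{eq:modulus}.

\step3 We prove (ii). By \eqref{eq:H2} we may take $N_1=C\lambda(t_1)^{C_1}$. We let $\delta'\to0$ and find, for $|s-\tilde s|\le\lambda(t)^{-1/2}$,
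\[
|\theta(s)-\theta(\tilde s)|\le C\lambda(t_1)^{C_1}\lambda(t)^{-\nu/4}+8\lambda(t_1)^{-1/4}.
\]
We choose $t_1$ such that $\lambda(t_1)=\lambda(t)^{\nu/(8C_1)}$. If this number is less than $\lambda(0)$, we take $t_1=0$, in which case $N_1$ is arbitrarily small. Either way we obtain a bound $C\lambda^{-\sigma_1}$ with $\sigma_1>0$.

For $|h|\le\lambda^{-1/2}$, we take a geometric mean of this bound, of (i) and of \eqref{eq:H2}:
\[
|q(s,n)-\theta(s)|\le C\eta^{1/2}\lambda^{-\sigma_1/4}\min\big(1,\lambda^{C_1}|h|^{1/4}\big)^{1/4}.
\]
We sum over dyadic values of $|h|$ with the help of \eqref{eq:H2}. This range contributes at most $C\eta^{1/2}\lambda^{1-\sigma_1/4}(1+\ln\lambda)$ to $E$. The range $|h|>\lambda^{-1/2}$ contributes at most $8\eta C_1\lambda^{1/2}$. This proves \eqref{eq:osc}.

\step4 We prove (iii). By \eqref{eq:H1} and \eqref{eq:osc}, $|\dot\theta|\le C\lambda^{1-\sigma}$. The velocity satisfies $|v|\le C(1+|x|)$ uniformly in time. So, for $s$ in a bounded set and $t<t'<T$, the point of the graph with abscissa $s$ at time $t'$ had abscissa $s+O(T-t)$ at time $t$. By \eqref{eq:osc}, $|\theta(t',s)-\theta(t,s)|\le C(T-t)^\sigma$. Since $\partial_tf=\Pi v$ is locally bounded, the proof is complete.
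\end{proof}

\section{Formation of a needle}

\subsection{The case $\alpha>1$}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Assumption \ref{as:line} is invariant under dilations and under multiplication of $u_0$ by a constant. We may thus assume $R=T=1$. By \eqref{eq:typeI} it then gives
\begin{equation}\label{eq:small}
\Delta_0\ln(2+\|u_0\|_\infty/\Delta_0)\le C\delta.
\end{equation}
In Steps 1 and 2 the constants depend only on $d$ and $p$. Let $\theta_1\le\theta_0$ be small. We consider a time interval $[0,t_*]$ on which the axis is a material graph and
\begin{equation}\label{eq:boot1}
|\theta|\le\theta_1,\qquad u\,|\xi|^\kappa\le2\Delta_0\lambda^{1/2}.
\end{equation}

\step1 We estimate the effect of the thickness, which is measured by
\[
D(s):=\int\frac1{|w_1-s|^p}\min\Big(1,\frac{|\xi(w)|}{|w_1-s|}\Big)u(w)\,\dd w.
\]
By \eqref{eq:typeI} and \eqref{eq:boot1}, we have $u\le2\Delta_0\lambda^{1/2}\max(|\xi|,\ell)^{-\kappa}$, where $\ell^{-\kappa}=\lambda^C\|u_0\|_\infty/\Delta_0$. Since $0<p<1$, an integration over $w'\in\R^{d-1}$ gives
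\[
\int\min\Big(1,\frac{|\xi(w)|}{|h|}\Big)u(s+h,w')\,\dd w'\le C\Delta_0\lambda^{1/2}\max(|h|,\ell)^{p-1}.
\]
The support has diameter at most $1$. Therefore, by \eqref{eq:small},
\begin{equation}\label{eq:D}
D\le C\Delta_0\lambda^{1/2}\big(1+\ln^+(1/\ell)\big)\le C\delta\lambda^{3/4}.
\end{equation}
Let $y=(s,f(t,s))$. If $|\xi(w)|\le|w_1-s|$, then $|w-y|\le3|w_1-s|$. Hence
\begin{equation}\label{eq:marg}
\int\frac{\mu(n)}{|h|^p}\,\dd n\le3g(y)+D(s)\le C\lambda,\qquad\text{and so}\qquad E\le C\theta_1\lambda.
\end{equation}

\step2 We improve \eqref{eq:boot1}. By \eqref{eq:slope}, \eqref{eq:proj1} and \eqref{eq:D}, condition \eqref{eq:H1} holds with $\eta=C\delta$. Thus $|\theta|\le C\delta$.

Next, let $x$ be a characteristic, $s=x_1$ and $y=(s,f(t,s))$. We have the identity
\[
v(x)-v(y)=-g(x)(x-y)-\int\big(|x-w|^{-p}-|y-w|^{-p}\big)(y-w)\,u(w)\,\dd w.
\]
We also have
\[
\big||x-w|^{-p}-|y-w|^{-p}\big|\,|y-w|\le C|x-y|\,|w_1-s|^{-p}.
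\]
Indeed, both distances are at least $|w_1-s|$. This settles the case $|y-w|\le2|x-y|$, and in the other case we use the mean value theorem. Since $\Pi(x-y)=\xi$, we deduce from \eqref{eq:xi} and \eqref{eq:proj2} that
\[
|\dot\xi+g\xi|\le C|\xi|\,\big(E(s)+D(s)\big).
\]
As $\dot u=\kappa gu$, the terms containing $g$ cancel in the product $u|\xi|^\kappa$. Wherever this product is not zero,
\begin{equation}\label{eq:balance}
\Big|\frac{\dd}{\dd t}\ln\big(u|\xi|^\kappa\big)\Big|\le C(E+D).
\end{equation}
By \eqref{eq:D} and \eqref{eq:marg}, it follows that $u|\xi|^\kappa\le\Delta_0e^{C\delta}\lambda^{C\theta_1}$. We choose $\theta_1$ such that $C\theta_1\le\frac12$, and then $\delta$ small. Both inequalities in \eqref{eq:boot1} are strictly improved. By continuity, they hold on $[0,T)$.

\step3 We remove the loss. The constants may now depend on $u_0$. Since $p+1<d$, the kernel $\nabla^3K$ is locally integrable, and $\|\nabla A\|_\infty\le C\|u\|_\infty\le C\lambda^C$. We differentiate \eqref{eq:slope} with respect to $a_1$ and use $|A|\le C\lambda$. Gr\"onwall's lemma gives $|\partial_{a_1}\theta|\le C\lambda^C$ and $e^\phi\le\lambda^C$. Hence $|\partial_s\theta|\le C\lambda^C$. Together with \eqref{eq:marg}, this proves \eqref{eq:H2}.

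Proposition \ref{prop:straight} now gives $E\le C\lambda^{1-\sigma}$. The right-hand side of \eqref{eq:balance} is therefore integrable on $[0,T)$, and Theorem \ref{thm:sub} follows.
\end{proof}

\subsection{The case $\alpha=1$}

Let $p=1$ and let Assumption \ref{as:thin} hold. By \eqref{eq:diam}, $T\le1$. We now follow all the \emph{fibers}, that is, the images of the lines $\{x'=\varepsilon b\}$, $b\in\overline B_1$. Their union is called the \emph{tube}. As long as they are material graphs $x'=f(t,s,b)$, the quantities $\theta$, $Y$, $\Pi$ and $\phi$ are defined at every point of the tube.

Write $w(n,b)=(n,f(t,n,b))$. If this point is $X(t,a)$, we set $\rho(n,b)=\psi(a_1,b)e^\phi$. For any test function $F$,
\[
\int Fu\,\dd x=\iint F(w(n,b))\,\rho(n,b)\,\dd n\,\dd b,\qquad\text{and}\qquad\mu(n)=\int\rho(n,b)\,\dd b.
\]
Let $\omega(s)$ be the diameter of the section of the tube by $\{x_1=s\}$. It is $2\theta_0$-Lipschitz in $s$. For $x$ in the tube we define
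\[
L(x)=-\ln\max_b|x'-f(t,x_1,b)|,\qquad\cR(x)=\int\frac{|\Pi(w-x)|}{|w-x|^2}\,u(w)\,\dd w,
\]
where $\Pi$ is taken at $x$. The maximum lies between $\omega(x_1)/2$ and $\omega(x_1)$. The sine of the angle between $z$ and $Y$ is at most $|\Pi\hat z|$, and therefore
\begin{equation}\label{eq:AY}
|AY|\le2\cR.
\end{equation}

\begin{prop}[Estimates in the tube]\label{prop:tube}
There are $C_*,c_*>0$, depending only on $d$ and $C_0$, such that for $\varepsilon$ small the fibers are material graphs on $[0,T)$ and, everywhere in the tube,
\begin{equation}\label{eq:boot2}
|\theta|\le\theta_0,\qquad\mu+\cR\le C_*\lambda,\qquad L\ge\tfrac34|\ln\varepsilon|\,e^{c_*\phi}.
\end{equation}
Moreover, every fiber satisfies \eqref{eq:H1} and \eqref{eq:H2} on $[0,T)$.
\end{prop}

\begin{proof}
We denote by $C_d$ constants which depend only on $d$. Other constants may depend on $d$, $C_0$, $C_*$ and $c_*$, but not on $\varepsilon$. We denote by $\eta$ any quantity of the form $C\varepsilon^c$.

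At $t=0$ we have $\theta=\phi=0$, $\mu+\cR\le C_dC_0$ and $L\ge|\ln\varepsilon|-\ln2$. So \eqref{eq:boot2} holds strictly if $C_*$ is large. The quantities $\theta$, $\mu$, $\cR$ and $\ln L-c_*\phi$ are continuous in time along the characteristics, uniformly in the tube. It therefore suffices to assume \eqref{eq:boot2} on $[0,t_*]$ and to improve it there. We do this in five steps.

\step1 We prove H\"older bounds which are polynomial in $\lambda$. Define
\[
N=\sup\frac{|\theta(x)-\theta(\tilde x)|}{|x-\tilde x|^{1/4}},\qquad
P=\sup\frac{|\phi(x)-\phi(\tilde x)|+|\theta(x)-\theta(\tilde x)|}{|x_1-\tilde x_1|^{1/4}},
\]
\[
H=\sup_{n\ne s}\frac1{|n-s|^{1/4}}\int|\rho(n,b)-\rho(s,b)|\,\dd b.
\]
The supremum in $N$ is over all pairs in the tube, and that in $P$ over pairs on the same fiber. They are finite because the flow is $C^2$. We claim that
\begin{equation}\label{eq:holder}
N+P+H\le C_1\lambda^{C_1}.
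\end{equation}

By \eqref{eq:slope} and \eqref{eq:AY}, $|\dot\phi|\le2C_*\lambda$, so $e^\phi\le\lambda^{2C_*}$. The oscillation of $\rho$ between two points of a fiber is thus at most
\[
\big(\rho(n,b)+\rho(s,b)\big)P|h|^{1/4}+C\lambda^{4C_*}\min(1,|h|).
\]
Hence
\begin{equation}\label{eq:HP}
H\le2C_*\lambda P+C\lambda^{4C_*}.
\end{equation}

Let $x,\tilde x$ be in the tube, and set $r=|x-\tilde x|$ and $s=x_1$. Let $A_r$ and $g_r$ be the parts of the integrals $A(x)$ and $g(x)$ coming from $|x-w|>2r$. We show that
\begin{equation}\label{eq:comm}
\big|(AY)(x)-(AY)(\tilde x)-A_r\big(Y(x)-Y(\tilde x)\big)\big|\le Cr^{1/4}(\lambda N+H).
\end{equation}
We write
\begin{equation}\label{eq:split}
(AY)(x)=\int\nabla^2K(x-w)\big(Y(x)-Y(w)\big)u(w)\,\dd w+\iint\mathcal K_x(n,b)\,\rho(n,b)\,\dd n\,\dd b,
\end{equation}
where $\mathcal K_x(n,b)=-\partial_n\big[\nabla K(x-w(n,b))\big]$.

Consider the first integral. Since $\cM\le2\lambda$, the region $|x-w|\le2r$ contributes $O(\lambda Nr^{1/4})$, both for $x$ and for $\tilde x$. In the complementary region, the difference of the two integrands is
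\[
\Big[\nabla^2K(x-w)\big(Y(x)-Y(\tilde x)\big)+O\big(Nr|x-w|^{-7/4}\big)\Big]u(w).
\]
The error again integrates to $O(\lambda Nr^{1/4})$.

Consider the second integral. For almost every $b$, the integral of $\mathcal K_x$ over any interval has norm at most $2$, and $\int_\R(\mathcal K_x-\mathcal K_{\tilde x})\,\dd n=0$. In the difference we may therefore replace $\rho(n,b)$ by $\rho(n,b)-\rho(s,b)$. For $|h|>2r$ we use $|\mathcal K_x-\mathcal K_{\tilde x}|\le Cr/h^2$. For $|h|\le2r$ we use $|\mathcal K_x|\le C/|h|$. In the term containing $\mathcal K_{\tilde x}$ we add and subtract $\rho(\tilde x_1,b)$, and use $|\mathcal K_{\tilde x}|\le C/|n-\tilde x_1|$ together with the bound on its integral. Integrating first in $b$, we find that each term is $O(Hr^{1/4})$. This proves \eqref{eq:comm}.

For a unit vector $\mathsf e\in\R^{d-1}$ we have
\begin{equation}\label{eq:damp}
\mathsf e\cdot\Pi\nabla^2K(z)(0,\mathsf e)=\frac{1-(\mathsf e\cdot\hat z')(\mathsf e\cdot\Pi\hat z)}{|z|}.
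\end{equation}
Consequently $\mathsf e\cdot\Pi A_r(0,\mathsf e)\ge g_r-\cR(x)$. Let $\Theta=|\theta(x)-\theta(\tilde x)|$. By \eqref{eq:slope}, \eqref{eq:AY} and \eqref{eq:comm},
\[
\dot\Theta\le-g_r\Theta+Cr^{1/4}(\lambda N+H),\qquad
\frac{\dd}{\dd t}|\phi(x)-\phi(\tilde x)|\le g_r\Theta+Cr^{1/4}(\lambda N+H).
\]
Moreover $\dot r\ge-(g_r+C\lambda)r$. Indeed, $|\nabla K(x-w)-\nabla K(\tilde x-w)|$ is at most $r/|x-w|+Cr^2/|x-w|^2$ when $|x-w|>2r$, and at most $2$ otherwise.

We have no good bound on $g_r$, but it can be discarded. It has the favorable sign in the derivative of $\Theta/r^{1/4}$, and it cancels in the derivative of the numerator of $P$. For points on the same fiber we also have $r\le2|x_1-\tilde x_1|$ and $|\frac{\dd}{\dd t}\ln|x_1-\tilde x_1||\le2C_*\lambda$. With \eqref{eq:HP}, we obtain
\[
(N+P)(t)\le C\int_0^t\big(\lambda(N+P)+\lambda^{4C_*}\big)\,\dd t'.
\]
Now \eqref{eq:holder} follows from Gr\"onwall's lemma and \eqref{eq:HP}.

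\step2 We show that thick sections carry little mass. Let
\[
r_0=\varepsilon^{1/4}\lambda^{-4(C_1+1)},\qquad\text{so that}\qquad(\lambda N+H)\,r_0^{1/4}+\lambda r_0\le\eta.
\]
We call a section \emph{thin} if $\omega(s)\le r_0^2$, and \emph{thick} otherwise.

Suppose that $\omega(s)\ge r_0^2/2$. Then $L\le\frac12|\ln\varepsilon|+C\ln\lambda+\ln4$ on this section. By \eqref{eq:boot2} and $\phi\ge0$, this forces $|\ln\varepsilon|\le C\ln\lambda$ and $e^{c_*\phi}\le C\ln\lambda$. Hence $\mu(s)|\ln r_0|\le C\lambda^{1/4}$, and $\lambda^{-1/4}\le\eta$. We have proved that
\begin{equation}\label{eq:thick}
\mu(s)|\ln r_0|\le\eta\lambda^{1/2}\qquad\text{whenever }\omega(s)\ge r_0^2/2.
\end{equation}
The function $\mu$ is supported in an interval of length at most $1$. Treating thin and thick sections separately, we get
\begin{equation}\label{eq:D0}
D_0(s):=\int_{|h|>r_0}\min\Big(1,\frac{\omega(n)}{|h|}\Big)\frac{\mu(n)}{|h|}\,\dd n\le C\lambda r_0+\eta\lambda^{1/2}\le\eta\lambda^{1/2}.
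\end{equation}

\step3 We estimate the slopes. Let $x$ be in the tube and $s=x_1$. We apply \eqref{eq:proj1} to the fiber through $x$. The mass located in $|h|>r_0$ contributes $O(D_0)$ to $\dot\theta-\cL\theta$. The part of $\cL\theta$ coming from $|h|\le r_0$ is $O(\lambda Nr_0^{1/4})=O(\eta)$.

For the part of $AY$ coming from $|h|\le r_0$, we use \eqref{eq:split} restricted to this range. The first integral is $O(\lambda Nr_0^{1/4})$. In the second we replace $\rho(n,b)$ by $\rho(s,b)$, with an error $O(Hr_0^{1/4})$. There remains
\begin{equation}\label{eq:ends}
\int\rho(s,b)\Big[\nabla K\big(x-w(s-r_0,b)\big)-\nabla K\big(x-w(s+r_0,b)\big)\Big]\dd b.
\end{equation}
If the section is thick, this is $O(\eta\lambda^{1/2})$ by \eqref{eq:thick}. To treat thin sections, set $\delta_b=|x'-f(t,s,b)|$. For every section, and for all $h$ and $b$,
\begin{equation}\label{eq:geom}
|w(n,b)-x|\ge\tfrac12(|h|+\delta_b),\qquad|\Pi(w(n,b)-x)|\le\delta_b+CN|h|(|h|+\delta_b)^{1/4}.
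\end{equation}
If the section is thin, then $\delta_b\le r_0^2$. The image of \eqref{eq:ends} by $\Pi$ is then $O(\lambda(r_0+Nr_0^{1/4}))=O(\eta)$.

Thus \eqref{eq:H1} holds for every fiber. So does \eqref{eq:H2}, by \eqref{eq:boot2} and \eqref{eq:holder}, with a constant independent of $\varepsilon$. Proposition \ref{prop:straight} gives
\begin{equation}\label{eq:E}
|\theta|\le\eta,\qquad E\le\eta\lambda^{1-\sigma}.
\end{equation}
This improves the first inequality in \eqref{eq:boot2}.

\step4 We estimate $\cR$ and $\mu$. By \eqref{eq:proj2}, the range $|h|>r_0$ contributes at most $E+2D_0$ to $\cR(x)$. By \eqref{eq:geom}, the range $|h|\le r_0$ contributes at most
\[
\iint_{|h|\le r_0}\Big(\frac{4\delta_b}{(|h|+\delta_b)^2}+\frac{CN}{|h|^{3/4}}\Big)\rho(n,b)\,\dd n\,\dd b\le8\mu(s)+C(H+\lambda N)r_0^{1/4}.
\]
Here we have again replaced $\rho(n,b)$ by $\rho(s,b)$ in the first term. Therefore
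\begin{equation}\label{eq:R}
\cR(x)\le8\mu(s)+\eta\lambda^{1-\sigma}.
\end{equation}
If the section is thin, the part of the tube above $[s,s+r_0]$ lies in a ball of radius $2r_0$. The mean of $\mu$ on this interval is then at most $2\cM$, and so
\begin{equation}\label{eq:mu}
\mu(s)\le2\cM+Hr_0^{1/4}\le2\cM+\eta\qquad\text{on thin sections.}
\end{equation}
With \eqref{eq:thick} and $\cM\le2\lambda$, this gives $\mu+\cR\le37\lambda$. The second inequality in \eqref{eq:boot2} is improved, provided $C_*>37$.

\step5 We compare thinning with growth. Let $x$ be a characteristic in the tube, $s=x_1$ and $\omega=\omega(s)$. Let $y$ be a point of the same section at maximal distance from $x$, so that $|x-y|\ge\omega/2$. We apply \eqref{eq:xi} to the fiber through $y$.

If $|h|\ge10\omega$, the vector $z$ joining $w(n,b)$ to any point of the segment $[x,y]$ satisfies $|z'|\le\omega+\theta_0|h|\le|h|/8$. The quantity \eqref{eq:damp} is then at least $1/(2|h|)$. If $|h|\le10\omega$, we only use $|\nabla K|\le1$. We obtain, for almost every $t$,
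\[
\dot L\ge\frac12\int_{|h|\ge10\omega}\frac{\mu(n)}{|h|}\,\dd n-C_d\sup_{|h|\le10\omega}\mu(n).
\]
On a thin section we keep only $10\omega\le|h|\le r_0$ in the integral, and we use $|\mu(n)-\mu(s)|\le H|h|^{1/4}$. Since $r_0\ge\sqrt\omega$ and $L$ is large,
\[
\dot L\ge\mu(s)\Big(\ln\frac{r_0}{10\omega}-C_d\Big)-\eta\ge\frac14\mu(s)L-\eta.
\]
On a thick section we have $\omega(n)\ge\omega/2\ge r_0^2/2$ for $|h|\le10\omega$. By \eqref{eq:thick}, $\dot L\ge-\eta\lambda^{1/2}$ and $\mu(s)\le\eta\lambda^{1/2}$. In both cases, recalling \eqref{eq:slope}, \eqref{eq:AY} and \eqref{eq:R},
\begin{equation}\label{eq:rates}
\frac{\dd}{\dd t}\ln L\ge\frac14\mu(s)-\eta\lambda^{1/2},\qquad\dot\phi\le16\mu(s)+\eta\lambda^{1-\sigma}.
\end{equation}
We take $c_*=1/64$. The derivative of $\ln L-c_*\phi$ is then at least $-\eta\lambda^{1-\sigma}$, which is integrable. Hence
\[
L\ge e^{-\eta}(|\ln\varepsilon|-\ln2)\,e^{c_*\phi}.
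\]
This improves the last inequality in \eqref{eq:boot2}, and Proposition \ref{prop:tube} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Every section contains a point at which $e^\phi\ge c\,\mu(s)$. For $\varepsilon$ small, \eqref{eq:boot2} therefore gives
\begin{equation}\label{eq:width}
\omega(s)\le2\exp\big(-\mu(s)^{c_*}\big).
\end{equation}

Next we bound $\cM$ from below. Let $\Phi(t)$ be the supremum of $\phi$ over the tube. Since $\cM\le2\sup\mu\le Ce^\Phi$, we have $\Phi\to\infty$. By \eqref{eq:rates}, $\Phi'\le Ce^\Phi+\lambda^{1-\sigma}$. Thus $\exp(-\Phi+\int_0^t\lambda^{1-\sigma})$ has derivative at least $-C$ and tends to $0$ at time $T$. It follows that $e^\Phi\ge c\lambda$.

On the other hand, \eqref{eq:rates}, \eqref{eq:mu} and \eqref{eq:thick} give $\Phi(t)\le C+C\int_0^t\cM$. For $t'\le t$ we have $\cM(t')\le\min(2\lambda(t'),\cM(t))$. This integral is therefore at most $C+C\ln(2+\cM(t))$. We conclude that, for $t$ close to $T$ and some $c>0$,
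\begin{equation}\label{eq:Mlow}
\cM(t)\ge\lambda^c.
\end{equation}
On a section where $\mu$ is maximal we have $\mu\ge\cM/2$ and $\|u\|_\infty\ge c\,\mu\,\omega^{1-d}$. The theorem follows from \eqref{eq:width} and \eqref{eq:Mlow}.
\end{proof}

\subsection{Non-existence of radial blow-up limits}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have checked \eqref{eq:H1} and \eqref{eq:H2} for the axis, in the proof of Theorem \ref{thm:sub} and in Proposition \ref{prop:tube}. The convergence of $f$ thus follows from Proposition \ref{prop:straight} (iii).

Let $\mathfrak m$ be a blow-up limit, and write $s_k=x_{k,1}$. Since $\mathfrak m\ne0$, the total mass is finite and $\cM(t_k)\to\infty$, we have $r_k\to0$. Along a subsequence, the curves $(\Gamma_{t_k}-x_k)/r_k$ either leave every compact set or converge to a line parallel to $e$. To show that $\mathfrak m$ is supported in such a line, it is therefore enough to prove that, for all $R,\tau>0$,
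\begin{equation}\label{eq:off}
\int_{|w_1-s_k|\le Rr_k,\ |\xi(w)|\ge\tau r_k}u(t_k,w)\,\dd w=o\big(\cM(t_k)\,r_k^p\big),
\end{equation}
where $\xi$ refers to the axis.

\step1 Let $\alpha>1$. By Theorem \ref{thm:sub} we have $u\le C|\xi|^{-\kappa}$. The integral in \eqref{eq:off} is then at most $CR\tau^{p-1}r_k^p$. This proves (i).

\step2 Let $\alpha=1$. The sections on which $\mu\le\cM^{1/2}$ contribute at most $2Rr_k\cM^{1/2}$ to \eqref{eq:off}. On the other sections, \eqref{eq:width} and \eqref{eq:Mlow} give $|\xi|\le\omega\le\exp(-\lambda^c)$ on the support of $u$. So \eqref{eq:off} holds as soon as $r_k$ is bounded from below by a power of $T-t_k$ along a subsequence.

In the remaining case we have $r_k\le r_0(t_k)$ for large $k$. For $|s-s_k|\le Rr_k$,
\[
\int|\rho(s,b)-\rho(s_k,b)|\,\dd b\le H(Rr_0)^{1/4}=O(1)=o(\cM).
\]
Since $\mathfrak m\ne0$, we deduce that $\mu(s_k)\ge c\cM$. The section at $s_k$ is thus thin by \eqref{eq:width}, and $\mu(s_k)\le3\cM$ by \eqref{eq:mu}. Above the interval $|s-s_k|\le Rr_k$, the slopes of all the fibers differ from that of the axis at $s_k$ by $O(Nr_0^{1/4})=o(1)$.

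Hence, up to an error which tends to zero against continuous functions with compact support, $\mathfrak m_k$ is a superposition of uniform measures on lines parallel to $e$. So $\mathfrak m$ is invariant under the translations along $e$. This proves (ii).

\step3 Suppose that $\mathfrak m$ is radially symmetric about some point. If it is supported in a line, it is a Dirac mass, because $d\ge2$. If it is invariant under the translations in one direction, it is invariant under all translations, and is a multiple of the Lebesgue measure. Both cases are incompatible with $\mathfrak m\ne0$ and the bound $\mathfrak m(B_R(y))\le R^p$, valid for all $y$ and $R$, since $0<p<d$. Theorem \ref{thm:main} is proved.
\end{proof}

\end{document}
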